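# Flow past a symmetric body must reverse: back-flow for the Navier–Stokes equations at high Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prandtl and Blasius predicted that the flow next to a body set in motion reverses within a time that stays bounded as the Reynolds number grows. We prove this for the two-dimensional Navier–Stokes equations, for every smooth symmetric body and every nonnegative speed history. Asymptotically, reversal occurs no later than boundary-layer theory predicts at the rear stagnation point. We assume no analyticity, stability or smallness, and no validity of the Prandtl expansion.

## 1. Introduction

Let $\mathcal O\subset\mathbb R^2$ be a compact body, bounded by a $C^\infty$ Jordan curve and symmetric about the $Z_1$-axis. Let $u^E$ be the circulation-free potential flow past $\mathcal O$ with $u^E\to e_1$ at infinity. Let $Z_r$ be its rear stagnation point, and put $a=\partial_1u_1^E(Z_r)>0$. For the unit disc, $a=2$.

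Fix a speed $\gamma\in C^\infty([0,\infty))$ with $\gamma\ge0$ and $\gamma\not\equiv0$. Outside $\mathcal O$ we solve
$$u_t+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0,$$
$$u|_{\partial\mathcal O}=0,\qquad u\to\gamma(t)e_1\ \text{at infinity},\qquad u|_{t=0}=\gamma(0)u^E .$$
The case $\gamma\equiv1$ is the impulsive start. With $n$ the normal pointing into the fluid, the first time of back-flow is
$$T_\nu=\inf\{t>0:\ \partial_nu\cdot u^E<0\text{ somewhere on }\partial\mathcal O\}\in[0,\infty].$$

Boundary-layer theory [2, 11, 19] describes the flow near $Z_r$ by
$$g_t+fg_y-g_{yy}=g(2a\gamma-g),\qquad f=\int_0^y(a\gamma-g)\,dy',\qquad y>0. \tag{1}$$
We call a solution $g\in C((0,\infty)\times[0,T])$ **attached** if:

- $g(\cdot,0)=0$, and $g(0+,t)=a\gamma(t)$ for almost every $t$;
- $0\le g\le a\gamma$, and $g$ is nonincreasing in $y$.

Let $t_*$ be the supremum of the $T$ for which an attached solution exists. This is the classical reversal time. Define also
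$$\phi(t)=a\gamma(t)e^{-a\int_0^t\gamma},\qquad D^{1/2}\phi(t)=\frac d{dt}\int_0^t\frac{\phi(s)\,ds}{\sqrt{\pi(t-s)}},\qquad t_C=\inf\{t>0:D^{1/2}\phi(t)<0\}.$$

**Theorem 1.** *For every such body and speed,*
$$\limsup_{\nu\to0}T_\nu\le t_*\le t_C<\infty .$$
*For the impulsive start, $t_C<0.86/a$. In particular, a circular cylinder of radius $R$, started impulsively at speed $U$, develops back-flow before time $0.43R/U$ at every sufficiently large Reynolds number.*

For the cylinder, the classical numerical value is $t_*\approx0.32R/U$ [11]. We do not use it.

**Theorem 2.** *Let $0<T<T'$, and suppose $T_\nu\ge T'$ along a sequence $\nu\to0$. Then, with $\omega=\operatorname{curl}u$,*
$$\sup_{t\le T}\|u-\gamma u^E\|_{L^2}^2+\nu\int_0^T\!\!\int_{\partial\mathcal O}|\omega||u^E|\le C|\log\nu|^{-6/5}. \tag{2}$$
*Moreover, (1) has an attached solution on $[0,T]$. For each $t\le T$, locally uniformly in $\{Z_1>0\}$,*
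$$\nu^{-1/2}u(Z_r+\sqrt\nu Z,t)\to\big(f(Z_1,t),\,-Z_2f_y(Z_1,t)\big). \tag{3}$$

### Previous results

*Stokes flow.* Chang–Kang [3] and Kang–Min [14] proved sign changes of the wall shear for the half-space Stokes system with localized boundary data. They showed that the far-field reversal time is a zero of the Caputo half-derivative of the data. Chang–Kang also treated Navier–Stokes solutions of small amplitude by perturbation. The time $t_C$ is a high-Reynolds-number counterpart of their criterion. The exponential factor in $\phi$ comes from the nonlinearity, and it forces reversal even if the body never slows down.

*The Prandtl model.* Steady separation was proved by Dalibard–Masmoudi [5], Shen–Wang–Zhang [21] and Duong–Ghoul–Iyer–Maekawa [7]. Unsteady back-flow was proved by Wang–Zhu [23], and blow-up by E–Engquist [8] and Kukavica–Vicol–Wang [16]. These results do not transfer to Navier–Stokes. The unsteady expansion is justified for short times under analyticity [20, 1], or under Gevrey regularity and concavity [9], and it can be unstable for smooth data [12].

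*Navier–Stokes flow.* Ghil–Ma–Wang [10] characterized separation as a bifurcation of the streamline pattern. Constantin–Kukavica–Vicol [4] proved the inviscid limit when the wall shear opposes the Euler slip, or is small in its direction. Attached flow has the other sign, which is the unfavorable one in their energy identity.

To my knowledge, the occurrence of back-flow at high Reynolds number had not been proved for any body moving at constant speed. Theorem 1 bounds the first reversal time from above. It does not give a lower bound, locate the first reversal, or describe the later flow.

### Method

Suppose there is no back-flow. Then the vorticity has one sign in each half of the domain. This forces the skin friction to be small at a rate that is summable over dyadic scales (Section 4). Consequently the full outer strain reaches the scale $\sqrt\nu$ at $Z_r$ (Section 5). The limit at that scale is a Navier–Stokes flow in a half-plane (Section 6). A rigidity theorem identifies it with the solution of (1) (Sections 7–9), and that solution reverses.

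We borrow several ideas: Kato's boundary test functions [15], Delort's symmetrization [6], the good sign on a symmetry axis of Lopes Filho–Nussenzveig Lopes–Xin [17], the moment method of Iftimie–Sideris–Gamblin [13], Ukai's unknown [22], and the induction of Morrey–Nirenberg [18].

Rescaling length and time, we assume that $a=1$ and that the potential of $u^E$ increases by $8$ between the two stagnation points. The resulting value of $u^E$ at infinity plays no role. We fix a smooth cutoff $0\le\theta\le1$ with $\theta=1$ on $[0,1]$ and $\theta=0$ on $[2,\infty)$.

## 2. The stagnation-point layer

**Lemma 3.** *An attached solution on $[0,T]$ is unique and satisfies*
$$|y^l\partial_y^lg|\le C^{l+1}l!\qquad(l\ge0). \tag{4}$$
*Moreover $t_*\le t_C<\infty$, and $t_C<0.86$ if $\gamma\equiv1$.*

*Proof.* Put $m(t)=\exp(-\int_0^t\gamma)$ and $Y=m(t)y$. Since $0\le f\le\gamma y$, comparison gives $g\le Ce^{Ct-Y}$. In the variables $(Y,t)$,
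$$g_t-m^2g_{YY}=\partial_Y\Big(g\int_0^Yg\Big)+2\gamma g-2g^2 .$$
For $0<\vartheta\le\pi/8$, consider holomorphic functions on $|\arg Y|<\vartheta$ with norm $\sup|e^Yg|$. Integrating along the ray through $Y$ shows that, for $s\le1$, the Dirichlet heat operators $e^{s\partial_Y^2}$ and $e^{s\partial_Y^2}\partial_Y$ have norms at most $C$ and $Cs^{-1/2}$. These bounds are uniform in $\vartheta$. The boundary value contributes a superposition of functions $\operatorname{erfc}(Y/2\sqrt s)$, which has bounded norm.

Picard iteration therefore gives a solution for a time depending only on the initial norm, $\gamma$ and $T$. The same estimates on the real half-line give uniqueness. After each time step, the three-lines theorem in $\log Y$ lets us decrease $\vartheta$ until the norm is at most twice the a priori real bound. Finitely many steps reach $T$, and Cauchy's estimates give (4).

An attached solution satisfies $g_t-g_{yy}\ge\gamma g$. Thus $mg$ dominates the caloric function $v$ with boundary value $\phi$ and zero initial value. Since $v\le mg\le\phi$, we get $D^{1/2}\phi=-v_y(0,\cdot)\ge0$ on $(0,T]$. Hence $t_*\le t_C$.

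If $t_C=\infty$, then $\int_0^t\phi(s)(t-s)^{-1/2}ds$ is nondecreasing and eventually positive. But its integral over $(0,T)$ is at most $2\sqrt T\int_0^\infty\phi\le2\sqrt T$ for every $T$, a contradiction.

Finally, for $\gamma\equiv1$,
$$e^t\sqrt{\pi t}\,D^{1/2}\phi=1-\frac{\sqrt t}2\int_0^t\frac{e^s-1}{s^{3/2}}\,ds\le1-t-\frac{t^2}6-\frac{t^3}{30}.$$
The right side is negative at $t=0.86$. ∎

## 3. Consequences of the absence of back-flow

From now on $T<T'\le T_\nu$. Implicit constants may depend on $\mathcal O,\gamma,T,T'$, but not on $\nu$.

We use the following standard facts for fixed $\nu$. There is a unique solution with $u-\gamma u^E\in C_tL^2\cap L^2_tH^1$. It is symmetric, and smooth up to the wall for $t>0$. Interior regularity, applied after extending $u$ by $\gamma(0)u^E$ to negative times, shows that $\omega\to0$ locally uniformly as $t\to0$. It also gives $|\omega|\le C_\nu\operatorname{dist}(\cdot,\mathcal O)^{-2}$ near the body. Comparison with $Ce^{Ct-|Z|}$ gives exponential decay of $\omega$ at infinity, and hence of $\nabla\omega$.

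### Coordinates

Let $\mathcal W$ be the complex potential of $u^E$ that vanishes at $Z_r$. It is a Joukowski map composed with the exterior Riemann map, and the latter is smooth up to the boundary. The relation $\mathcal W=-z^2/2$ maps the lower half of the fluid conformally onto
$$Q=\{z=x+iy:\ x,y>0\}.$$
The wall becomes $(0,4)\times\{0\}$, the point $Z_r$ becomes $0$, and the downstream axis becomes $\{x=0\}$. The factor $J=|dZ/dz|^2=|z|^2/|u^E|^2$ satisfies
$$J(0)=1,\qquad J\approx\frac{(1+|z|)^3}{|z-4|},\qquad|\nabla\log J|\lesssim1+\frac1{|z-4|}.$$

Write $\nabla^\perp=(-\partial_y,\partial_x)$. The stream function of $u^E$ is $xy$, and that of $u$ satisfies
$$\Delta\psi=J\omega,\qquad J\omega_t+\nabla^\perp\psi\cdot\nabla\omega=\nu\Delta\omega. \tag{5}$$
We have $\psi=0$ on $\partial Q$ and $\nabla\psi=0$ on the wall. For $t<T_\nu$, we have $\omega\ge0$ on the wall and $\omega=0$ on the rest of $\partial Q$.

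### Positivity

We claim that $\omega\ge0$ in $Q$ for $t<T_\nu$. Because the initial data may be incompatible, we argue by duality in the physical variables.

Solve $\varphi_s+u\cdot\nabla\varphi+\nu\Delta\varphi=0$ backward from time $t$, with zero wall values. Take odd $C_c^\infty$ final data that are nonnegative in the lower half. Then $\varphi\ge0$ there, and $\frac d{ds}\int\omega\varphi=\nu\int_{\partial\mathcal O}\omega\,\partial_n\varphi\ge0$. Since $u\in L^\infty+L^4_{t,Z}$, the usual $H^1$ estimate bounds $\|\nabla\varphi(s)\|_2$ down to $s=0$. Hence
$$\int\omega\varphi=-\int(u-\gamma u^E)\cdot\nabla^\perp\varphi\to0\qquad(s\to0),$$
which proves the claim.

Put $d\mu=J\omega\,dx\,dy\ge0$. The Green function of $Q$ is
$$G(z,z')=\frac1{4\pi}\log(1+q),\qquad q=\frac{16xyx'y'}{|z-z'|^2|z+z'|^2}.$$
Since $\gamma xy-\psi$ has finite Dirichlet integral and zero trace,
$$\psi=\gamma xy-\int G(\cdot,z')\,d\mu',\qquad E(t):=\int_Q|\nabla(\psi-\gamma xy)|^2=\iint G\,d\mu\,d\mu'. \tag{6}$$
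Divide the first identity by $y$ and let $y\to0$. The no-slip condition and Fatou's lemma give
$$\int\frac{x'y'}{|z'^2-x^2|^2}\,d\mu'\le\frac\pi4\gamma(t)\qquad(0\le x\le4). \tag{7}$$

We will use the kernel
$$P=\frac q{1+q}=P_1P_2,\qquad P_1=\frac{4xx'}{|z+\bar z'|^2}\le1,\qquad P_2=\frac{4yy'}{|z-\bar z'|^2}\le1 .$$
It satisfies $P\le4\pi G$. If $y\lesssim x$, then $|z^2-x^2|\lesssim xy\le|z^2-\bar z'^2|$. Therefore (7) gives
$$\int P\,d\mu'\lesssim xy\qquad(y\lesssim x\le4). \tag{8}$$

### The weak formulation

Let $\varphi\ge0$ be smooth, bounded with bounded derivatives, zero on $\{y=0\}$, and supported in $\{x\le x_1\}$ for some $x_1<4$. Put $V=J^{-1}(\varphi_y,-\varphi_x)$, viewed also as a complex number, and $V'=V(z')$. Test (5) with $\varphi$, insert (6), and symmetrize in $z,z'$. This gives
$$\frac d{dt}\int\varphi\,d\mu\le\int\Big(\varphi_t+\gamma V\cdot\nabla(xy)+\frac\nu J\Delta\varphi\Big)d\mu+\nu\int_{y=0}\omega\varphi_y\,dx-\frac1{8\pi}\iint PH\,d\mu\,d\mu', \tag{9}$$
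where
$$H=\frac{V_1}x+\frac{V_2}y+\frac{V_1'}{x'}+\frac{V_2'}{y'}-2\operatorname{Re}\frac{V-V'}{z-z'}-2\operatorname{Re}\frac{V+V'}{z+z'} .$$
The only term dropped is $-\nu\int_{x=0}\varphi\,\omega_x\,dy\le0$. So equality holds if $\varphi$ vanishes on the axis.

Also $\int\varphi\,d\mu\to0$ as $t\to0$. On $\{y\ge x\}$ this follows by dominated convergence. On $\{y\le x\le4\}$, integrating (7) against $x\,dx$ bounds the mass of $\mu$. The strip $y<h$ thus contributes $O(h)$, and the remainder tends to zero.

## 4. The skin friction

It is essential in Section 5 that the exponent below exceeds $1$.

**Proposition 4.** *Let $0<x_0<4$, $r=\frac1{10}\min(x_0,4-x_0)$ and $\varepsilon=\nu/(x_0r)$. Then*
$$\nu\int_0^T\!\!\int_{|x-x_0|\le r/2}\omega(x,0,t)\,dx\,dt\lesssim x_0r^2\Big(\varepsilon+\log^{-6/5}(2+1/\varepsilon)\Big).$$

*Proof.* **Step 1: a local identity.** For $|x-x_0|\le r$, define
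$$m_h(x,t)=\int\frac{h\,x'y'}{|z'+x|^2(h+|z'-x|)^3}\,d\mu' .$$
By (7), $\sum_{h\text{ dyadic}}m_h\lesssim1$. Moreover, $m_h$ changes by a bounded factor when $x$ moves by $O(h)$.

Let $h\le L\le r/10$ and $\varphi=\chi(x,t)\,y\,\theta(y/h)$. Here $0\le\chi\le1$ is supported in $|x-x_0|\le r$, and $|\partial_x^i\chi|\lesssim L^{-i}$. On the support of $\varphi$ we have $J^{-1}\approx r/x_0$. The field $(x_0/r)V$ is bounded, and its second component is $O(y/L)$. Its Lipschitz constant is $O(1/L)$ on $\{y\le h\}$ and $O(1/h)$ everywhere. Hence
$$\frac{x_0}r|H|\lesssim\frac1L+\frac{\mathbf 1_{\max(y,y')\ge h}}{h+|z-z'|}.$$

By symmetry we may assume $z\in\operatorname{supp}\varphi$. Then $|z+\bar z'|\approx|z'+x|$. If also $\max(y,y')\ge h$, then $|z-\bar z'|\approx h+|z-z'|\approx h+|z'-x|$. Together with (8), this gives
$$\int P|H|\,d\mu'\lesssim ry\Big(\frac1L+\frac{m_h}h\Big).$$
The linear terms satisfy $|V\cdot\nabla(xy)|\lesssim ry/L$ and $|\Delta\varphi|\lesssim y/h^2$.

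Now measure lengths in units of $r$ and $\mu$ in units of $x_0r$, leaving time unchanged. Put
$$\tau=\varepsilon\,\omega|_{y=0}\ge0,\qquad p_h(x,t)=h^{-2}\int_{|x'-x|\le h,\ y'\le2h}y'\,d\mu'\lesssim m_h(x,t).$$
If $\chi(\cdot,t)$ is supported in an interval $I$ of length at least $h$, the equality (9) yields
$$\Big|\frac d{dt}\int\varphi\,d\mu-\int\varphi_t\,d\mu-\int\tau\chi\,dx\Big|\lesssim\int_Ip_h\Big(\frac hL+\frac\varepsilon h+m_h\Big)dx. \tag{10}$$

Extend $\mu$ and $\tau$ by zero to $t<0$. Fix a small $L_0$ depending on $T'-T$. Cover the region of integration by boundedly many squares $S_0$ of side $L_0$ in the $(x,t)$-plane. For a square $S\subset2S_0$ of side $L\le L_0$, take $\chi=1$ on $S$, supported in the concentric square $2S$. Then (10) gives
$$\iint_S\tau\lesssim\iint_{2S}p_h\Big(\frac hL+\frac\varepsilon h+m_h\Big)\qquad(h\le L). \tag{11}$$
Taking $h=L=L_0$ proves the proposition unless $\varepsilon$ is small. So assume that $n=\log(1/\varepsilon)$ is large.

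**Step 2: a first bound.** Average (11) over dyadic $h\in[\varepsilon,L]$. Since $\sum_hp_h\lesssim1$, we obtain
$$\iint_S\tau\lesssim|S|/n\qquad\text{if }L\ge\varepsilon^{1/2}. \tag{12}$$

**Step 3: improvement.** Choose a dyadic $h\in[\varepsilon^{1/2},\varepsilon^{1/4}]$ with $\iint_{2S_0}m_h\lesssim1/n$. Put $K=n^{1/5}$ and cover $S_0$ by a grid of squares of side $L=Kh$. Call a square $S$ *good* if $p_h\le1/K$ on $2S$. For such a square, the integrand on the right of (11) is $O(m_h/K)$. The good squares therefore contribute $O(1/(Kn))$ in total.

If $S$ is bad, then $p_h(x_1,t_1)>1/K$ at some point of $2S$. Apply (10) with both scales equal to $2h$, and with a time-independent $\chi$ equal to $1$ on $|x-x_1|\le h$. Then $\int\varphi\,d\mu\ge h^2/K$ at time $t_1$. Because $\tau\ge0$, its time derivative is at least $-Ch$. Consequently $m_h\gtrsim1/K$ for $|x-x_1|\le h$ and $t_1\le t\le t_1+ch/K$. Thus
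$$\iint_{3S}m_h\gtrsim h^2/K^2=|S|/K^4 .$$
The bad squares have total area $O(K^4/n)$. By (12) they contribute $O(K^4/n^2)$. Both contributions are $O(n^{-6/5})$. ∎

*Proof of (2).* Summing Proposition 4 over intervals that shrink geometrically toward $0$ and $4$ gives
$$\nu\int_0^T\!\!\int_0^4\omega\,x\,dx\,dt\lesssim|\log\nu|^{-6/5}.$$
The field $\gamma u^E$ solves the Euler equations, so the relative energy identity gives $E'\le CE+2\gamma\nu\int_0^4\omega\,x\,dx$. Since $E(0)=0$, Gronwall's inequality proves (2). ∎

## 5. Vorticity at intermediate scales

**Proposition 5.** *There is $R_0$ such that the following holds for $R_0\le R\le\nu^{-1/2}$ and $t\le T$. Put*
$$\ell=R\sqrt\nu,\qquad s=\sqrt{x^2+\ell^2},\qquad\varpi=s^{-2}\min(1,y/s).$$
*Then*
$$\int_{x\le1}\varpi\,d\mu+\int\frac{xy}{(1+|z|)^3}\,d\mu\lesssim(\log R)^{-1/5}.$$

*Proof.* The function $xy/(1+|z|)^3$ has finite Dirichlet integral and zero trace. By (6), the second term is therefore $O(\sqrt E)$, which suffices by (2).

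For the first term, choose a smooth nondecreasing $\Theta$ with $\Theta(v)=v$ for $v\le\frac12$ and $\Theta=1$ for $v\ge2$. Put
$$\varphi=\theta(x)s^{-2}\Theta(y/s),\qquad I(t)=\int\varphi\,d\mu\gtrsim\int_{x\le1}\varpi\,d\mu .$$
Direct differentiation gives
$$0\le V_1\lesssim s^{-3}\mathbf 1_{y\le2s},\qquad|V_2|\lesssim\varpi/s,\qquad|\nabla V|\lesssim s^{-4}. \tag{13}$$

*Linear terms.* Since $\nu\le s^2$, the first integrand on the right of (9) is $O(\varpi/J)$. On $1\le x\le2$ we have $\varpi/J\lesssim xy/(1+|z|)^3$. So this term is $O(I+\sqrt E)$. By Proposition 4, the time integral of the wall term is at most
$$C\sum_{r\text{ dyadic}}\frac{r^3}{(r+\ell)^3}\Big(\frac\nu{r^2}+\log^{-6/5}\big(2+r^2/\nu\big)\Big)\lesssim(\log R)^{-1/5}.$$

*Distant quadratic terms.* Split $\theta(x)=\theta(4x)+(\theta(x)-\theta(4x))$. For the second piece $H$ is bounded, so its contribution is $O(E)$. Let $V$ now denote the field of the first piece. It is supported in $x\le\frac12$ and satisfies (13).

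Pairs with one point in $\{x>1\}$ contribute $-\int V\cdot\nabla v\,d\mu$, where $v=\int_{x'>1}G\,d\mu'$. We have $\|\nabla v\|_2^2\le E$, and $v$ extends by odd reflections to a harmonic function on $|x|<1$. Hence $|v_x|\lesssim\sqrt E\,y$ and $|v_y|\lesssim\sqrt E\,x$ for $x\le\frac12$. By (13), these pairs contribute $O(I)$.

*Remaining quadratic terms.* Let $x,x'\le1$ and $D=s+|z-z'|$, so that $D\ge s'$. From (13), $H\ge b(z,z')+b(z',z)$, where
$$b(z,z')=\frac{V_1}x-Cs^{-3}\Big(\frac1{|z|}+\frac1D\Big).$$
We claim that the negative part of $b$ satisfies
$$\int_{x'\le1}Pb_-\,d\mu'\lesssim(1+I)\,\varpi(z).$$
Fix a small $c>0$ and consider three cases.

1. If $x\ge c|z|$, then $b_-\lesssim s^{-3}/|z|$. By (8) the integral is $O(s^{-3}y)=O(\varpi)$.
2. If $x<c|z|$ and $y\le s/2$, then $|z|\le s$, $x\le\frac14$ and $V_1\approx s^{-3}$. So $b\ge0$ when $c$ is small.
3. If $y>s/2$, then $|z-\bar z'|\gtrsim D$. Hence $P_2(y^{-1}+D^{-1})\lesssim D^{-1}\min(1,y'/D)$. Also $P_1\le\min(1,4x/|z-z'|)\lesssim s/D$. Therefore $Pb_-\lesssim s^{-2}D^{-2}\min(1,y'/D)\lesssim\varpi(z)\varpi(z')$.

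This proves the claim. Altogether,
$$I(t)\le C(\log R)^{-1/5}+C\int_0^t(I+I^2).$$
For large $R_0$, a continuity argument finishes the proof. ∎

## 6. The limit at scale $\sqrt\nu$

We first record an interior estimate.

**Lemma 6.** *Let $B$ be the unit disc. Suppose $J\omega_t+v\cdot\nabla\omega=\Delta\omega$ on $\frac32B\times[0,t_1]$, where $J=J(z)\in[\frac12,2]$, $\operatorname{div}v=0$ and $\omega(0)=0$. Then, uniformly in $t_1$,*
$$\sup_t\|\omega\|_{L^4(B)}\lesssim\Big(1+\sup_t\|v\|_{L^{3/2}(\frac32B)}\Big)^{10}\sup_t\|\omega\|_{L^{1/3}(\frac32B)} .$$

*Proof.* Take a space-time cutoff $\chi$, compactly supported in $\frac32B$ in space, that equals $1$ on $B\times\{t\}$ and vanishes before time $t-1$. Put $h=\chi^{40}\omega^2$. Testing with $\chi^{80}\omega^3$ gives
$$\frac d{dt}\int Jh^2+c\|\nabla h\|_2^2\lesssim\int(1+|v|)\,h^{39/20}|\omega|^{1/10}\lesssim\|1+|v|\|_{3/2}\,\|\omega\|_{1/3}^{1/10}\,\|\nabla h\|_2^{39/20}.$$
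The last step uses Hölder's inequality with $\frac23+\frac3{10}+\frac1{30}=1$, followed by Sobolev's inequality. Apply Young's inequality and integrate in time. ∎

Now set
$$\psi_\nu=\nu^{-1}\psi(\sqrt\nu z,t),\qquad\omega_\nu=\omega(\sqrt\nu z,t),\qquad J_\nu=J(\sqrt\nu z),$$
and extend $\psi_\nu,\omega_\nu$ oddly in $x$. They solve (5) with viscosity $1$, and $J_\nu\to1$ locally uniformly. The bound (7) is invariant under this scaling. Proposition 5 gives
$$\int_{0<x\le\nu^{-1/2}}\frac{y\,d\mu_\nu}{(1+x)^2(1+|z|)}\lesssim1,\qquad\int_{Q\cap\{|z|\ge R\}}\frac{xy}{|z|^4}\,d\mu_\nu\lesssim(\log R)^{-1/5}. \tag{14}$$

For $z_0=x_0+iy_0$ with $y_0>0$, put $B=B(z_0,y_0/4)$ and $\Gamma=y_0|z_0|$.

**Lemma 7.** *For $z_0$ in any bounded set and $\nu$ small, the pair $(\psi,\omega)=(\psi_\nu,\omega_\nu)$ satisfies, for all $t\le T$,*
$$y_0^{-2}\int_B|\psi|+\int_B|\omega|\le C\Gamma, \tag{H1}$$
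$$y_0^{3/2}\|\omega\|_{L^4(B)}\le C\Gamma(1+\Gamma)^{10}, \tag{H2}$$
$$\int_B\frac{|\omega(z)|}{|z-\zeta|}\,dz\le C|z_0|\qquad(\zeta\in\bar B,\ \operatorname{Re}\zeta=0). \tag{H3}$$
*The constant $C$ does not depend on the bounded set.*

*Proof.* We may assume $x_0\ge0$. The map $W=z^2$ sends $2B\cap Q$ into a half-disc of radius $C\Gamma$ about $x_0^2$, with Jacobian comparable to $|z_0|^2$. The integral over this half-disc of the half-plane Green function with pole $W'$ is $O(\Gamma^3\operatorname{Im}W'/|W'-x_0^2|^2)$. So (6) and (7) give
$$\int_{2B}|\psi|\lesssim\Gamma y_0^2,\qquad\int_{2B}|xy\,\omega|\lesssim\Gamma^2. \tag{15}$$

If $x_0\ge y_0$, it follows that $\int_{2B}|\omega|\lesssim\Gamma$. If $x_0\le y_0$, then (14) gives $\int_{2B}|\omega|\lesssim(1+y_0)^3/y_0$, which is $O(\Gamma)$ for $y_0\ge1$. In both cases, rescale $B$ to unit size by the Navier–Stokes scaling. Elliptic estimates bound the velocity by $C\Gamma$ in $L^{3/2}(\frac32B)$, and Lemma 6 gives (H2).

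It remains to treat $x_0\le y_0\le1$. After the same rescaling, with $x$ still measured from the axis, we have $\int|x\omega|\lesssim y_0^2$ and $\int|\omega|\lesssim1/y_0$. Hölder's inequality gives
$$\|\omega\|_{1/3}\lesssim y_0^2,\qquad\int|x|^{1/3}|\omega|\lesssim1 .$$
A pair of opposite unit vortices at distance $2|x|$ has velocity of $L^{3/2}$ norm $C|x|^{1/3}$. So the odd vorticity in $2B$ and its mirror image induces a velocity bounded in $L^{3/2}$. The harmonic remainder is controlled by (15). Lemma 6 again gives (H2), and (H1) follows.

For $y_0\le4$, (H3) follows from (H2). Let $y_0\ge4$, with $\bar B$ meeting the axis. By (14), $\int_{2B}(1+|x|)^{-2}|\omega|\lesssim1$. Thus the region $|x|\ge1$ contributes $O(y_0)$ to (H3), and also to the velocity on $B(\zeta,1/y_0)$. The harmonic part of that velocity is $O(y_0)$ as well. The strip $|x|\le1$ carries mass $O(1)$.

After rescaling $B(\zeta,1/y_0)$ to unit size, both norms on the right in Lemma 6 are therefore $O(1)$. Hence $B(\zeta,1/(2y_0))$ contributes $O(y_0)$ to (H3). So does the rest of the strip, by its mass bound. ∎

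Elliptic estimates and (H1)–(H2) imply
$$|\nabla\psi(z_0)|\le C|z_0|(1+\Gamma)^{10}. \tag{16}$$
In particular, the velocity is locally bounded up to the wall.

**Compactness.** By (H2), (16) and the equation, a subsequence satisfies $\omega_\nu(t)\rightharpoonup\omega(t)$ in $L^4_{\rm loc}(\{y>0\})$ for every $t$. The limit is weakly continuous in time and $\omega(0)=0$.

We can pass to the limit in (6). The tail is uniformly small by (14), and (H1) gives $\int_{|z|<R,\,y<h}y|\omega_\nu|\le C_Rh$. So for each $t$, in $C^1_{\rm loc}(\{y>0\})$,
$$\psi_\nu\to\psi=\gamma xy-\int_QG\,\omega,\qquad\text{and}\qquad\int_Q\frac{xy}{|z|^4}\,\omega\le\frac\pi4\gamma . \tag{17}$$
From now on $\psi$, $\omega=\Delta\psi$ and $u=\nabla^\perp\psi$ denote this limit. The function $\psi$ is continuous in $(z,t)$, odd in $x$, and zero on the wall. Moreover $\omega\ge0$ in $Q$, the bounds (H1)–(H3) hold for every $z_0$, and
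$$\omega_t+u\cdot\nabla\omega=\Delta\omega. \tag{18}$$

**The no-slip condition survives.** Let $0\le\chi(x,t)\in C_c^\infty((0,\infty)\times(0,T))$. Test the equation for $\omega_\nu$ with
$$\chi\,\theta(y)\big(\sqrt{y^2+h^2}-h\big).$$
There are no boundary terms. The velocity and the mass are bounded on the support. The last factor is convex, with second derivative at least $1/(3h)$ on $[0,h]$. Hence $\iiint_{y<h}\chi\omega_\nu\le C_\chi h$.

Integrating $\Delta\psi_\nu=J_\nu\omega_\nu$ over $0<y<h$ now gives $\iint\chi\,\partial_y\psi_\nu(x,h,t)\,dx\,dt=O(h)$, uniformly in $\nu$. Using oddness and local boundedness, we conclude that
$$u(\cdot,y,\cdot)\to0\quad\text{in }\mathcal D'_{x,t}\quad\text{as }y\to0. \tag{19}$$
Below, "no-slip" means (19).

## 7. A local Stokes estimate without pressure

Fix $z_0$ with $y_0\ge0$, and let $D_r=\{|x-x_0|<r,\ |y-y_0|<r,\ y>0\}$. We consider two settings.

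- **Tangential.** The norm $\|\cdot\|_\sigma$ is the supremum over $y$ of the $C^\sigma$ norm in $x$. No-slip holds on any part of the wall that bounds $D_{10r}$.
- **Interior.** We have $y_0>10r$, and $\|\cdot\|_\sigma$ is the $C^\sigma$ norm in both variables.

The norms are made dimensionless using the length $r$, and $\|\cdot\|_0$ is the supremum norm.

**Lemma 8.** *Let $U$ be bounded, continuous and divergence-free on $D_{10r}\times[0,t]$. Suppose $\operatorname{curl}(U_s-\Delta U-F_1-\operatorname{div}F_2)=0$. In either setting, for $\sigma=\frac12,\frac32,\dots$,*
$$\|U(t)\|_{\sigma,D_r}\le C_\sigma\Big(\sup|U|+\|U(0)\|_\sigma+\int_0^t\|F_1\|_\sigma\,ds+r\sup_s\|F_2\|_{(\sigma-1)_+}\Big).$$
*The constant is independent of $r$, $t$ and $z_0$.*

*Proof.* Scale to $r=1$. In this proof $\|\cdot\|_{-1/2}$ denotes the corresponding Hölder–Zygmund norm.

*The heat equation.* Suppose $v_s-\Delta v=f_1+\operatorname{div}f_2$ in $D_9$, with wall trace $b$ if the wall is present. Then
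$$\|v(t)\|_{\sigma,D_5}\lesssim\|v(0)\|_\sigma+\int_0^t\|f_1\|_\sigma+\sup_s\big(\|v\|_{L^1}+\|b\|_\sigma+\|f_2\|_{\sigma-1}\big). \tag{20}$$
To see this, cut off the data and solve the Dirichlet problem in the half-plane, or the whole-plane problem in the interior setting. The maximum principle handles $v(0)$, $f_1$ and $b$.

For $f_2$, decompose dyadically in frequency, using only the $x$-frequency in the tangential setting. At frequency $2^j$, the operator $e^{s\Delta}\operatorname{div}$ has $L^\infty$ norm $O(s^{-1/2}e^{-c4^js})$. Its time integral is $O(2^{-j})$. For low frequencies use the bound $O(\min(s^{-1/2},s^{-3/2}))$ from $L^1\cap L^\infty$ to $L^\infty$.

The difference between $v$ and this solution is caloric in $D_7$ with zero initial and wall data. Extend it oddly across the wall and by zero to $s<0$. Interior estimates then give (20).

*Interior setting.* Let $N_0$ be the Newtonian kernel, smoothly truncated to the unit disc, and put $v=\nabla^\perp N_0*\operatorname{curl}U$. Then $U-v$ is the convolution of $U$ with a smooth kernel. The operator $U\mapsto v$ has order zero and annihilates gradients. So (20) applies to $v$ and proves the estimate.

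*Tangential setting.* Write $U=\nabla^\perp\Psi$ with $|\Psi|\lesssim\sup|U|$. If the wall is present, take $\Psi=0$ on and below it. Define
$$k_h(x)=\theta(2|x|)\,\theta(2h)\,\frac h{\pi(x^2+h^2)},\qquad\Lambda=-\partial_hk_h|_{h=0}\,*\,,\qquad\mathcal TF(y)=\int_0^1k_h*F(y+h)\,dh,$$
where convolutions are in $x$. Up to errors that decrease rapidly in $\xi$, together with their $h$-derivatives, $\hat k_h(\xi)=\theta(2h)e^{-h|\xi|}$. It follows that:

- $\Lambda$ has order one;
- $\mathcal T$ gains one tangential derivative, and $\mathcal T\partial_y$ has order zero;
- the kernels $(\partial_h^2+\partial_x^2)k_h$ and $(\partial_h+\Lambda)k_h$ are smooth in $x$, uniformly in $h$.

Let $\mathcal R$ denote any convolution operator whose kernel has compact support and bounded $x$-derivatives of all orders. Integration by parts in $h$ gives
$$v:=\mathcal T\Delta\Psi=-\Psi_y-\Lambda\Psi+\mathcal R\Psi .$$
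The operator $\mathcal T$ commutes with derivatives and uses only values above the given height. So $v$ solves the heat equation with source $\mathcal T\operatorname{curl}(F_1+\operatorname{div}F_2)$. By no-slip, its wall trace is $\mathcal R\Psi$. Its $L^2$ norm is $O(\sup|U|)$. Since $\mathcal T\operatorname{curl}$ has order zero, (20) bounds $\|v(t)\|_{\sigma,D_5}$ by the desired right-hand side.

Finally,
$$\Psi(y)=-\int_0^1\partial_h\big[k_h*\Psi(y-h)\big]\,dh=-\int_0^1k_h*(v-\mathcal R\Psi)(y-h)\,dh+\mathcal R\Psi,$$
where $v-\mathcal R\Psi=-\Psi_y-\Lambda\Psi$ is taken to be zero below the wall. This bounds $\|\Psi\|_{\sigma+1,D_3}$. The formula for $v$ then bounds $\|\Psi_y\|_{\sigma,D_1}$. ∎

## 8. Rigidity of stagnation-point flow

**Theorem 9.** *Let $\psi$ be continuous on $\{y\ge0\}\times[0,T]$, odd in $x$ and zero on the wall, with $\omega=\Delta\psi\ge0$ in $Q$. Assume (18), (19) and (H1)–(H3). Suppose*
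$$\psi(z,0)=xf_0(y),\qquad|y^l\partial_y^{l+1}f_0|\le C_0^{l+1}l!\quad(l\ge0).$$
*Then $\psi=xf(y,t)$ on some interval $[0,t_1]$ with $t_1>0$.*

The proof propagates analytic bounds inside a half-disc whose radius shrinks from $X$ to $\sqrt X$, and then lets $X\to\infty$. Outside that half-disc we use only (H1)–(H3) and the sign of $\omega$.

*Proof.* **Step 1: qualitative regularity.** By (16), $u$ is locally bounded. Iterating the tangential case of Lemma 8 with $F_2=-u\otimes u$ bounds every $\partial_x^ju$ locally, up to the wall. Next iterate the interior case for these derivatives, at scale $r\approx y$. This bounds every $y^l\partial_x^j\partial_y^lu$ on bounded sets, uniformly in time.

The same bounds hold for $u\cdot\nabla u=u_1\partial_xu+(u_2/y)\,y\partial_yu$, because $u_2/y=-\int_0^1\partial_xu_1(x,hy)\,dh$.

**Step 2: weights.** We choose constants in this order: $\kappa$ small, $M$ large, $A$ large, and then any sufficiently large $X$. Constants $C$ are independent of all four, and $C_\kappa$ may depend on $\kappa$. Put
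$$\lambda=A\log X,\qquad\rho(t)=Xe^{-\lambda t},\qquad t_1=\min(T,1/(2A)).$$
Then $\rho\ge\sqrt X$ on $[0,t_1]$. For $|z|<\rho(t)$ and $y>0$, put
$$d=\rho-|z|,\qquad\eta=\min(y,d),\qquad w=(d+X^{-2})^{1/\log X}\in[e^{-2},e^2].$$
These satisfy
$$\frac{\eta\rho}d\le2|z|,\qquad\partial_t\log w=-\frac{A\rho}{d+X^{-2}} . \tag{21}$$
For $\alpha=(j,l)$ and $k=j+l$, write $\partial^\alpha=\partial_x^j\partial_y^l$ and define
$$N_\alpha=\frac{k!}{(k+1)^3}(\kappa w)^{-k}d^{-j}\eta^{-l},\qquad W_\alpha=\begin{cases}(1+|z|)N_\alpha,&j=0,\\ \rho N_\alpha,&j\ge1.\end{cases}$$
Let $k_*=\lceil X^3\rceil+2$. We shall prove that, for $t\le t_1$,
$$|\partial^\alpha u|\le MW_\alpha\qquad(|z|<\rho(t),\ |\alpha|\le k_*). \tag{22}$$

If $\kappa$ is small in terms of $C_0$, then $|\partial^\alpha u(0)|\le CW_\alpha$ for all $\alpha$. Suppose (22) holds on $[0,t']$. We extend it to $t\le\min(t'+\delta,t_1)$, where $\delta>0$ may depend on $X$ and the solution, but not on $t'$. Finitely many extensions prove (22).

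**Step 3: order zero.** Let $|z_0|<\rho(t)$. If $\Gamma\le1$, then (16) gives (22) for $\alpha=0$. Otherwise put
$$t_-=\max\big(0,\ t-4y_0/(\lambda|z_0|)\big).$$
We have $t_-\le t'$ provided $\delta\le4/(\lambda X^2)$. If $t_->0$, then $\rho(t_-)\ge|z_0|+4y_0$, so $\eta=y$ on $B$ at time $t_-$. Hence (21) and (22) give $|\omega(t_-)|\le C_\kappa M|z_0|/y_0$ on $B$. If $t_-=0$, the initial data give the same bound.

Rescale $B$ to the unit disc centered at $0$, with velocity unit $|z_0|$. The viscosity is at most $4$, and the elapsed time is at most $16/\lambda$. Initially $|\omega|\le M_1:=C_\kappa M$. At all times,
$$\|\psi\|_1+\|\omega\|_1\le C,\qquad\|\omega\|_4\le CX^{20}.$$
Let $b_\pm=(\pm\omega-M_1)_+\mathbf 1_B$, and let $\mathcal K$ be the Biot–Savart kernel. The truncated vorticity is bounded by $M_1$ and has bounded mass. So on $\frac12B$,
$$u=\mathcal K*(b_+-b_-)+O(\sqrt{M_1}).$$

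The functions $b_+$ and $b_-$ live on opposite sides of the axis. Given $z\in\operatorname{supp}b_+$, let $\zeta$ be its projection onto the convex part of $\bar B$ on the other side. Then $\zeta$ lies on the axis, and $|z-z'|\ge|\zeta-z'|$ for $z'\in\operatorname{supp}b_-$. Thus (H3) gives $|\mathcal K*b_-|\le C$ on $\operatorname{supp}b_+$.

Put $\chi=(1-4|z|^2)_+$, $n=\lceil100\log X\rceil$ and $m=\int\chi^nb_+$. The function $b_+$ is a subsolution of the vorticity equation. Symmetrize its self-interaction, using
$$|\nabla\chi^n(z)-\nabla\chi^n(z')|\le Cn^2|z-z'|\big(\chi^{n-2}(z)+\chi^{n-2}(z')\big).$$
This gives
$$m'\le C(n\sqrt{M_1}+n^2)\int\chi^{n-2}b_+\le C(n\sqrt{M_1}+n^2)\,m^{1-2/n}.$$
Initially $m=0$. Hence $m^{2/n}\le C(\sqrt{M_1}+n)/\lambda\le10^{-2}$ if $A$ is large. It follows that
$$\int_{\frac14B}b_+\le(2/15)^n\le X^{-200},\qquad\|b_+\|_{L^3(\frac14B)}\le X^{-200/9}(CX^{20})^{8/9}\le C .$$
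The same holds for $b_-$. In the original units, $|u(z_0,t)|\le C_\kappa\sqrt M\,|z_0|$. For large $M$ this is (22) with $\alpha=0$.

**Step 4: products.** On $[0,t']$ and for $k<k_*$, the bound (22) gives
$$|\partial^\alpha\partial_xu|\le C_\kappa M(k+1)\frac\rho dN_\alpha,\qquad|\partial^\alpha\partial_yu|\le C_\kappa M\frac{k+1}\eta W_\alpha,\qquad|\partial^\alpha u_2|\le C_\kappa M(k+1)\frac{\rho\eta}dN_\alpha .$$
For the last bound, use $\partial_yu_2=-\partial_xu_1$ if $l\ge1$. If $l=0$ and $y\le d$, integrate this identity from the wall, noting that $d$ and $w$ increase toward the wall. If $l=0$ and $y\ge d$, use (22) directly.

Now apply Leibniz's rule, with $\sum_{|\beta|=i}\binom\alpha\beta=\binom ki$ and $\sum_i(i+1)^{-p}(k-i+1)^{-p}\le C(k+1)^{-p}$ for $p=2,3$. On $[0,t']$ we obtain
$$|\partial^\alpha(u\cdot\nabla u)|\le C_\kappa M^2(k+1)\frac\rho dW_\alpha\qquad(k<k_*), \tag{23}$$
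$$|\partial^\alpha(u\otimes u)|\le CM^2XW_\alpha\qquad(k\le k_*). \tag{24}$$

**Step 5: induction on the order.** Let $1\le k\le k_*$, and assume (22) for lower orders on the extended time interval. Fix $(z,t)$ and $\alpha=(j,l)$ of order $k$.

- If $l\ge1$, put $\alpha'=(j,l-1)$ and $r=\eta(z,t)/(100k)$, and use the interior setting.
- If $l=0$, put $\alpha'=(j-1,0)$ and $r=d(z,t)/(100k)$, and use the tangential setting.

Center $D_{10r}$ at $z$. Let $|\beta|\le2$, with $\beta$ purely tangential in the second case. For $z'\in D_{10r}$ and $s\le t$,
$$r^{|\beta|-1}W_{\alpha'+\beta}(z',s)\le C\kappa^{1-|\beta|}\,W_\alpha(z,t)\Big(\frac{w(z,t)}{w(z,s)}\Big)^k. \tag{25}$$
Indeed, $d$ and $w$ vary over $D_{10r}$ by factors $1+O(1/k)$, and so does $\eta$ when $l\ge1$. The quantities $\rho/d$, $1/d$ and $1/\eta$ are nondecreasing in time. A change of prefactor between $1+|z|$ and $\rho$ is covered by $1+|z'|\le2\rho(t)$ in one direction and by (21) in the other.

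Apply Lemma 8 with $\sigma=\frac32$ to $U=\partial^{\alpha'}u$, and divide by $r$. This bounds $|\partial^\alpha u(z,t)|$. By (25), the term $\sup|U|$ contributes at most $C\kappa MW_\alpha$, and the initial value contributes at most $C_\kappa W_\alpha$. By Step 1, the forcing on $(t',t]$, taken as $F_1$, contributes at most $W_\alpha$ if $\delta$ is small enough.

For the forcing on $[0,t']$ there are two cases.

*Case $r\ge X^{-2}$.* Then $d\ge X^{-2}$ and $k\le k_*-2$. Take $F_1=-\partial^{\alpha'}(u\cdot\nabla u)$. By (23), (25) and (21), its contribution is at most
$$C_\kappa M^2W_\alpha\int_0^t\frac{k\rho(s)}{d(z,s)}\Big(\frac{w(z,t)}{w(z,s)}\Big)^kds\le\frac{2C_\kappa M^2}AW_\alpha .$$

*Case $r<X^{-2}$.* Take $F_2=-\partial^{\alpha'}(u\otimes u)$. Only derivatives of order at most $k$ are needed. By (24) and (25), the contribution is at most $C_\kappa M^2Xr\,W_\alpha\le C_\kappa M^2W_\alpha/X$.

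Altogether,
$$|\partial^\alpha u(z,t)|\le\Big(C\kappa M+C_\kappa+C_\kappa M^2(A^{-1}+X^{-1})\Big)W_\alpha\le MW_\alpha$$
with the stated order of choices. This proves (22).

**Step 6: conclusion.** Fix $z$ and $t\le t_1$. The numbers $t_1$, $\kappa$ and $M$ do not depend on $X$. For large $X$, (22) gives
$$|\partial_x^2u(z,t)|\le C_\kappa M\rho/d^2\le C_\kappa MX^{-1/2}.$$
Letting $X\to\infty$ shows that $\partial_x^3\psi=0$. Since $\psi$ is odd in $x$, it equals $xf(y,t)$. ∎

## 9. Proofs of the main theorems

Let $\psi$ be the limit from Section 6. At time zero, $\psi=\gamma(0)xy$. By continuity there is a largest $t_0\in[0,T]$ such that $\psi=xf(y,t)$ on $[0,t_0]$.

We check that $g=\gamma-f_y$ is attached on this interval. We have $\omega=xf_{yy}$, so $f_{yy}\ge0$. Insert into (17) the identities
$$\int_0^\infty G(z,z')\,x'\,dx'=x\min(y,y'),\qquad\int_0^\infty\frac{x^2y}{|z|^4}\,dx=\frac\pi4 .$$
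This gives $g=\int_y^\infty f_{yy}$ and $0\le g\le\gamma$. In particular, $g$ decreases to zero as $y\to\infty$. By (19), $g(0+,t)=\gamma(t)$ for almost every $t$.

Equation (18) is the $y$-derivative of (1). So the two sides of (1) differ by a distribution in $t$ alone. Average against a smooth bump on $[Y,2Y]$ and let $Y\to\infty$. Every term tends to zero, because $g$ decreases boundedly to zero and $|f|\le\gamma y$. Hence (1) holds.

By Lemma 3, $f(\cdot,t_0)$ satisfies the hypothesis of Theorem 9. If $t_0<T$, that theorem, applied from time $t_0$, contradicts maximality. So $t_0=T$, and an attached solution exists on $[0,T]$. It is unique, so the whole sequence converges in (17). Returning to the physical variables gives (3). This proves Theorem 2.

Finally, suppose $\limsup_{\nu\to0}T_\nu>t_*$. Choose $t_*<T<T'<\limsup T_\nu$. Theorem 2 produces an attached solution on $[0,T]$, contrary to the definition of $t_*$. Together with Lemma 3, this proves Theorem 1. ∎
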